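\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{proof}[1][Proof]{\par\noindent{\it #1. --- }}{\hfill\rule{1.3mm}{2mm}\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\I}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dimension-Free Heat Kernel Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weighted Nash inequalities bound the kernel density of a Markov semigroup once a suitable weight has been guessed. We identify the optimal weight for every reversible diffusion with nonnegative Bakry--\'Emery curvature, and prove two-sided Gaussian bounds whose constants depend neither on the dimension nor on the potential. The argument shows that such a diffusion, if it has mixed in total variation at time $t$, has mixed uniformly at time $8t$. It follows that a large multiplicity of the spectral gap forces a cutoff, that the spectrum of a homogeneous space determines its mixing time, and that absolutely continuous central Gaussian semigroups on compact groups have continuous densities. As an illustration we find the log-concave measures whose semigroup is Hilbert--Schmidt.
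\end{abstract}

\section*{Introduction}

The inequality of J.~Nash \cite{nash} in $\R^n$,
$$
\|f\|_2^{1+n/2}\le C_n\,\|f\|_1\,\|\nabla f\|_2^{n/2},
$$
gives the quickest proof of the bound $p_t(x,y)\le Ct^{-n/2}$ on the heat kernel. Indeed the heat flow does not increase the $L^1$ norm, and the Dirichlet integral is the rate at which it dissipates the $L^2$ norm. The same reasoning applies to any symmetric Markov semigroup, and essentially describes those with bounded kernels \cite{coulhon}.

Many diffusions have unbounded kernels. For these, F.-Y.~Wang \cite{wang02} and D.~Bakry, F.~Bolley, I.~Gentil and P.~Maheux \cite{bbgm} replace $\|f\|_1$ by $\|fV\|_1$, where $V$ is a Lyapunov function, and obtain
\begin{equation}\label{eq:weight}
p_t(x,y)\le K(t)\,V(x)V(y).
\end{equation}
In this way it is shown in \cite{bbgm} that the semigroup of the measure $e^{-|x|^a}dx$ is Hilbert--Schmidt for $1<a<2$. That paper asks about optimal weights and leaves necessary and sufficient conditions aside. The problem of optimal non-uniform bounds is raised again in \cite{bgw}.

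On an $n$-dimensional manifold with nonnegative Ricci curvature, P.~Li and S.-T.~Yau \cite{liyau} gave a complete answer: $p_t(x,x)$ is comparable to the inverse volume of the ball $B(x,\sqrt t)$, with constants depending on $n$. Log-concave measures only satisfy the condition $CD(0,\infty)$ of Bakry and \'Emery, in which the dimension has disappeared. Under this condition the upper bound by volumes of balls survives \cite{gongwang,tamanini}, but it can be far from the truth. For $e^{-|x|^a}dx$ with $a>2$ it is unbounded, although the kernel is bounded \cite{kkr}. Matching lower bounds have been missing in this generality (see the discussion in \cite{tamanini}). For drifts of linear growth in $\R^n$ they are given in \cite{mpz}, with constants depending on $n$ and on the drift.

\bigskip

We prove two-sided bounds under $CD(0,\infty)$ alone. Let $\mu$ be the reversible measure and $\nu_t^x$ the law at time $t$ of the diffusion started at $x$. The volume of a ball and the distance are replaced by
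\begin{equation}\label{eq:md}
m_t(x)=\inf\Big\{\mu(A):\ \nu_t^x(A)\ge\frac12\Big\},\qquad d_t(x,y)=\cW_2(\nu_t^x,\nu_t^y),
\end{equation}
where $\cW_2$ is the quadratic Wasserstein distance. For all $t,x,y$ we obtain
\begin{equation}\label{eq:diag}
\frac1{4\,m_{t/2}(x)}\le p_t(x,x)\le\frac4{m_{t/8}(x)}
\end{equation}
and
\begin{equation}\label{eq:off}
\frac{\exp\big(-d_{t/4}(x,y)^2/t\big)}{4\sqrt{m_t(x)\,m_t(y)}}
\le p_t(x,y)\le
\frac{4\exp\big(-d_{t/2}(x,y)^2/16t\big)}{\sqrt{m_{t/12}(x)\,m_{t/12}(y)}}.
\end{equation}
The quantities \eqref{eq:md} are defined from the diffusion, but they only record its typical behaviour, which can be found by moment or coupling arguments. The value of a kernel, on the contrary, is usually governed by rare events. The upper bound in \eqref{eq:diag} fails as soon as a set of tiny measure traps a small fraction of the heat. The point is that curvature forbids this, in the same way in all dimensions.

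This has consequences in which $m_t$ and $d_t$ do not appear. If $\mu$ is a probability measure and $\delta(t)=\sup_x\|\nu_t^x-\mu\|_{TV}$, then
\begin{equation}\label{eq:unif}
\sup_{x,y}|p_{8t}(x,y)-1|\le\frac1{(1-\delta(t))^2}-1 .
\end{equation}
Thus the total variation and uniform mixing times agree up to a numerical factor. For general reversible processes the $L^q$ mixing times are comparable when $1<q\le\infty$, but $q=1$ is a true exception \cite{chensc}. A comparison including $q=1$ was obtained for flat tori in \cite{cdlp}, and for the classical compact symmetric spaces it follows from the computations of \cite{meliot}; see \cite{sc10} for related problems on compact groups. To our knowledge \eqref{eq:unif} is new even for closed manifolds with nonnegative Ricci curvature. It lets the trace of $P_t$ bound the total variation distance \emph{from below}. This confirms, for these diffusions, the suggestion of P.~Diaconis \cite{diaconis} that a high multiplicity of the first eigenvalue causes a cutoff. Since no constant depends on the dimension, the estimates also pass to infinite-dimensional compact groups.

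\bigskip

Everything follows from one sharp inequality between the R\'enyi entropies of the heat kernel, whose order is allowed to cross the value $1$. Its proof is short. The main ingredient is the local form of C.~Borell's reverse hypercontractivity \cite{borell}, due to Bakry, Bolley and Gentil \cite{bbg}. We dualize it against the invariant measure rather than against the heat kernel measure. Two earlier results are close in spirit. The varentropy estimate on which J.~Salez \cite{salez} bases his cutoff criterion corresponds to the derivative of our inequality at order $1$. For the Ricci flow, R.~Bamler \cite{bamler} bounds the heat kernel by the exponential of its entropy, with constants depending on the dimension.

\section{Setting and outline of the results}

Let $M$ be a complete connected Riemannian manifold with distance $d$, and $U$ a smooth function on $M$. The measure $d\mu=e^{-U}dx$ may be finite or infinite. The operator
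$$
L=\Delta-\nabla U\cdot\nabla
$$
is symmetric in $L^2(\mu)$, with Dirichlet form $\cE(f,f)=\int|\nabla f|^2d\mu$. It satisfies the condition $CD(\rho,\infty)$, where $\rho\in\R$, if
$$
\operatorname{Ric}+\nabla^2U\ge\rho .
$$
On $\R^n$, the condition $CD(0,\infty)$ says that $U$ is convex. Under $CD(\rho,\infty)$ the semigroup $P_t=e^{tL}$ is conservative. It has a smooth, positive and symmetric kernel $p_t$ with respect to $\mu$, and $\nu_t^x=p_t(x,\cdot)\mu$. Set
$$
\tau(t)=\frac{e^{2\rho t}-1}{2\rho},\qquad\text{with }\tau(t)=t\text{ if }\rho=0 .
$$

We use the following classical facts. Under $CD(\rho,\infty)$ one has $|\nabla P_tf|\le e^{-\rho t}P_t|\nabla f|$, and the local logarithmic Sobolev inequality
\begin{equation}\label{eq:lsi}
\Ent_{\nu_t^x}(f^2)\le4\,\frac{\tau(t)}{\tau'(t)}\int|\nabla f|^2\,d\nu_t^x
\end{equation}
holds for smooth bounded $f$ with bounded gradient \cite[Sections 3.2 and 5.5]{bgl}. Here $\Ent_\nu(g)=\int g\log g\,d\nu-\int g\,d\nu\,\log\int g\,d\nu$.

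When $\rho=0$, Wang's Harnack inequality and its logarithmic form read
\begin{equation}\label{eq:harnack}
(P_tf(x))^2\le e^{d(x,y)^2/2t}\,P_t(f^2)(y),\qquad H(\nu_t^x\,|\,\nu_t^y)\le\frac{d(x,y)^2}{4t},
\end{equation}
where $H(\cdot|\cdot)$ is the relative entropy; see \cite{wang97} and \cite[Section 5.6]{bgl}. Still for $\rho=0$, by the theorem of Otto and Villani (\cite{ov}, \cite[Section 9.6]{bgl}), inequality \eqref{eq:lsi} gives
\begin{equation}\label{eq:t2}
\cW_2(\sigma,\nu_t^x)^2\le4t\,H(\sigma\,|\,\nu_t^x)
\end{equation}
for every probability measure $\sigma$. In particular $d_t\le d$. The family of distances $d_t$ was studied by N.~Gigli and C.~Mantegazza \cite{gm}.

The function $m_t$ in \eqref{eq:md} is positive and finite. It is upper semicontinuous, hence measurable, because $p_t>0$ and $P_t\I_A$ is continuous.

\medskip

Section \ref{sec:abstract} contains the inequality between R\'enyi entropies, for any $\rho$. In section \ref{sec:kernel} we deduce \eqref{eq:diag} and \eqref{eq:off}, and characterize the weights in weighted Nash inequalities. Section \ref{sec:mixing} deals with mixing times and the spectrum, and section \ref{sec:groups} with compact groups. In section \ref{sec:convex} we estimate $m_t$ for log-concave measures.

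\medskip

\noindent{\bf Notation:} $\|\cdot\|_q$ is the norm of $L^q(\mu)$. For a probability measure $\nu$, a function $f\ge0$ and $r\neq0$ we write $\|f\|_{r,\nu}=(\int f^rd\nu)^{1/r}$. When $\log f$ is bounded we also write $\|f\|_{0,\nu}=\exp\int\log f\,d\nu$. These means are nondecreasing in $r\in\R$.

\section{The abstract inequality}\label{sec:abstract}

For positive $q\ne1$ let
$$
R_q(t,x)=\frac1{q-1}\log\int p_t(x,y)^q\,d\mu(y)\ \in[-\infty,+\infty].
$$
By the Chapman--Kolmogorov equation, $R_2(t,x)=\log p_{2t}(x,x)$. H\"older's inequality shows that $R_q$ increases with $q$. Under a curvature bound this order is reversed after a waiting time.

\begin{theorem}\label{thm:main}
Assume $CD(\rho,\infty)$. Let $0<s<t$, and let $\alpha$ and $q$ be positive numbers, different from $1$, such that
\begin{equation}\label{eq:clock}
\frac q{\tau(t)}\le\frac\alpha{\tau(s)} .
\end{equation}
Then
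$$
R_q(t,x)\le R_\alpha(s,x)\qquad\text{for all }x\in M .
$$
\end{theorem}

The case of interest is $\alpha<1<q$. To bound $R_\alpha$ from above it is then enough to know that $p_s(x,\cdot)$ is not large on \emph{some} event of positive probability, whereas $R_q$ controls all its large values. No functional inequality is assumed for $\mu$.

\begin{remark}\label{rem:sharp}
Condition \eqref{eq:clock} cannot be weakened. On $\R$, with $U(x)=vx$ and $\rho=0$, a Gaussian integration gives $R_q(t,0)=-v^2t/q+c(q,t)$, and $v$ may be arbitrarily large. With $U(x)=\rho x^2/2$ and $\rho>0$, it gives
$$
R_q(t,x)=\frac{\rho x^2}2\,\frac q{q+2\rho\,\tau(t)}+c(q,t,\rho),
$$
and $x$ may be arbitrarily large. In both cases the leading term is an increasing function of $q/\tau(t)$.
\end{remark}

Let $H(t,x)=\int\log p_t(x,\cdot)\,d\nu_t^x$ be the entropy of the heat kernel.

\begin{corollary}\label{cor:entropy}
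Under $CD(0,\infty)$ the entropy is finite, and
$$
H(t/2,x)\le\log p_t(x,x)\le H(t/4,x).
$$
\end{corollary}

\begin{proof}
Since $p_s(x,\cdot)\in L^2(\mu)$, the integral $H(s,x)$ is well defined in $[-\infty,\infty)$. By Jensen's inequality, $R_\alpha(s,x)\le H(s,x)\le R_2(s,x)$ for $\alpha<1$. By Theorem \ref{thm:main}, $R_\alpha(s,x)\ge R_2(2s/\alpha,x)=\log p_{4s/\alpha}(x,x)$. Now let $\alpha$ increase to $1$.
\end{proof}

The next lemma is the local reverse hypercontractivity of \cite{bbg}. We include the proof because we need the two exponents to have opposite signs.

\begin{lemma}\label{lem:reverse}
Under the assumptions of Theorem \ref{thm:main}, every bounded measurable $f\ge0$ satisfies
\begin{equation}\label{eq:reverse}
\|f\|_{1-1/q,\ \nu_t^x}\le\|P_{t-s}f\|_{1-1/\alpha,\ \nu_s^x}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $f$ is smooth, takes its values in an interval $[a,b]\subset(0,\infty)$, and is constant outside a compact set. For $\sigma\in[s,t]$ put
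$$
u=P_{t-\sigma}f,\qquad r=1-\frac{\tau(s)}{\alpha\,\tau(\sigma)},\qquad N(\sigma)=\int u^r\,d\nu_\sigma^x,\qquad\Psi(\sigma)=\log\|u\|_{r,\nu_\sigma^x}.
$$
Then $r'=(1-r)\tau'/\tau>0$. Moreover $a\le u\le b$, the gradient of $u$ is bounded, and
$$
(\partial_\sigma+L)u^r=r'u^r\log u+r(r-1)u^{r-2}|\nabla u|^2 .
$$
This function is bounded and the diffusion does not explode. So, by Dynkin's formula, $N'(\sigma)$ is its integral against $\nu_\sigma^x$. Where $r\ne0$ we have $\Psi=r^{-1}\log N$, and therefore
$$
r^2N\,\Psi'=r'\,\Ent_{\nu_\sigma^x}(u^r)-r^2(1-r)\int u^{r-2}|\nabla u|^2\,d\nu_\sigma^x .
$$
Inequality \eqref{eq:lsi} applied to $u^{r/2}$ reads
$$
\Ent_{\nu_\sigma^x}(u^r)\le\frac\tau{\tau'}\,r^2\int u^{r-2}|\nabla u|^2\,d\nu_\sigma^x .
$$
Hence $\Psi'\le0$ where $r\neq0$. The exponent $r$ vanishes at most once, and $\Psi$ is continuous there because $\log u$ is bounded. Thus $\Psi(t)\le\Psi(s)$. Since $r(s)=1-1/\alpha$, and $r(t)\ge1-1/q$ by \eqref{eq:clock}, this proves \eqref{eq:reverse} for such $f$.

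A measurable $f$ with values in $[a,b]$ is the limit in $L^1(\nu_t^x)$ of functions $f_j$ of the above kind. Then $P_{t-s}f_j$ tends to $P_{t-s}f$ in $L^1(\nu_s^x)$, so \eqref{eq:reverse} holds for $f$. For a general bounded $f\ge0$, apply this to $f+\eps$ and let $\eps$ decrease to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $R_\alpha(s,x)<+\infty$. Let $h=p_s(x,\cdot)$ and $r=1-1/\alpha$. For every positive $g\in L^1(\mu)$,
\begin{equation}\label{eq:holder}
\|g\|_{r,\nu_s^x}\le e^{R_\alpha(s,x)}\int g\,d\mu .
\end{equation}
Indeed, if $\alpha>1$, H\"older's inequality gives $\int g^rh\,d\mu\le(\int g\,d\mu)^r(\int h^\alpha d\mu)^{1/\alpha}$, and we raise this to the power $1/r$. If $\alpha<1$, we write $h^\alpha=(g^rh)^\alpha g^{1-\alpha}$ to get
$$
\int h^\alpha d\mu\le\Big(\int g^rh\,d\mu\Big)^\alpha\Big(\int g\,d\mu\Big)^{1-\alpha},
$$
and we raise this to the negative power $1/(\alpha-1)$.

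Let $f\ge0$ be bounded, integrable and nonzero. We apply \eqref{eq:holder} to $g=P_{t-s}f$, which is positive and has the same integral as $f$. Together with Lemma \ref{lem:reverse}, this yields
\begin{equation}\label{eq:key}
\|f\|_{1-1/q,\ \nu_t^x}\le e^{R_\alpha(s,x)}\int f\,d\mu .
\end{equation}

Put $k=p_t(x,\cdot)$. If $q>1$, take $f=k^q\,\I_B$ where $B$ is a ball. Then \eqref{eq:key} becomes
$$
\Big(\int_Bk^q\,d\mu\Big)^{1/(q-1)}\le e^{R_\alpha(s,x)},
$$
and we let $B$ increase to $M$.

If $q<1$, we may assume that $J=\int k^qd\mu$ is finite, since otherwise $R_q(t,x)=-\infty$. Take $f=\min(k^q,j)$. Then $\int f^{1-1/q}d\nu_t^x\le J+j^{1-1/q}$, so \eqref{eq:key} gives
$$
\big(J+j^{1-1/q}\big)^{q/(q-1)}\le e^{R_\alpha(s,x)}J ,
$$
and we let $j$ tend to infinity.
\end{proof}

\section{Universal two-sided bounds on the kernel}\label{sec:kernel}

\begin{theorem}\label{thm:kernel}
Under $CD(0,\infty)$, the bounds \eqref{eq:diag} and \eqref{eq:off} hold for all $t>0$ and $x,y\in M$. In particular
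$$
\frac14\int\frac{d\mu}{m_{t/2}}\le\tr P_t\le4\int\frac{d\mu}{m_{t/8}} .
$$
\end{theorem}

\begin{proof}
{\it On the diagonal.} If $\nu_s^x(A)\ge1/2$, the Cauchy--Schwarz inequality gives $1/4\le\mu(A)\,p_{2s}(x,x)$. This is the lower bound in \eqref{eq:diag}.

For the upper bound let $\ell>1/m_s(x)$ and $A=\{p_s(x,\cdot)>\ell\}$. Then $\mu(A)\le1/\ell<m_s(x)$, so $\nu_s^x(A)<1/2$. Therefore
$$
\int p_s(x,\cdot)^{1/2}\,d\mu=\int p_s(x,\cdot)^{-1/2}\,d\nu_s^x\ge\frac1{2\sqrt\ell}.
$$
This shows that $R_{1/2}(s,x)\le\log(4/m_s(x))$. By Theorem \ref{thm:main},
\begin{equation}\label{eq:Rq}
R_q(2qs,x)\le\log\frac4{m_s(x)}\qquad\text{for all }q>1 .
\end{equation}
The case $q=2$ is the upper bound in \eqref{eq:diag}. Integrating \eqref{eq:diag} gives the bounds on the trace.

\smallskip

{\it Upper bound off the diagonal.} Let $f=p_{t/2}(x,\cdot)$, $g=p_{t/2}(y,\cdot)$ and $\beta=\int\sqrt{fg}\,d\mu$. By H\"older's inequality, and by \eqref{eq:Rq} with $q=3$ and $s=t/12$,
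$$
p_t(x,y)=\int fg\,d\mu\le\beta^{1/2}\Big(\int f^3d\mu\Big)^{1/4}\Big(\int g^3d\mu\Big)^{1/4}
\le\frac{4\,\beta^{1/2}}{\sqrt{m_{t/12}(x)\,m_{t/12}(y)}} .
$$
The probability measure $\sigma=\beta^{-1}\sqrt{fg}\,\mu$ satisfies $H(\sigma|\nu_{t/2}^x)+H(\sigma|\nu_{t/2}^y)=-2\log\beta$. So \eqref{eq:t2} gives
$$
d_{t/2}(x,y)^2\le2\,\cW_2(\sigma,\nu_{t/2}^x)^2+2\,\cW_2(\sigma,\nu_{t/2}^y)^2\le-8t\log\beta .
$$
This proves the upper bound in \eqref{eq:off}.

\smallskip

{\it Lower bound off the diagonal.} By Jensen's inequality,
$$
\log p_t(x,y)=\log\int g\,d\nu_{t/2}^x\ge H(t/2,x)-H(\nu_{t/2}^x\,|\,\nu_{t/2}^y).
$$
By Corollary \ref{cor:entropy} and \eqref{eq:diag}, $H(t/2,x)\ge\log p_{2t}(x,x)\ge-\log(4m_t(x))$. Let $\pi$ be an optimal coupling of $\nu_{t/4}^x$ and $\nu_{t/4}^y$. The joint convexity of the relative entropy and \eqref{eq:harnack} give
$$
H(\nu_{t/2}^x\,|\,\nu_{t/2}^y)\le\int H(\nu_{t/4}^z\,|\,\nu_{t/4}^w)\,d\pi(z,w)\le\frac{d_{t/4}(x,y)^2}t .
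$$
It remains to exchange $x$ and $y$ and to average the two resulting bounds.
\end{proof}

\begin{remark}
Suppose that $U=0$ and that $M$ has dimension $n$. The Laplacian comparison theorem gives $\int d(x,\cdot)^2d\nu_t^x\le2nt$. Hence $d-2\sqrt{2nt}\le d_t\le d$ and $m_t(x)\le\mu(B(x,2\sqrt{nt}))$. Integrating the first inequality in \eqref{eq:harnack} over $y\in B(x,\sqrt t)$, with $f=\I_A$, gives $m_t(x)\ge\mu(B(x,\sqrt t))/7$. With volume doubling, \eqref{eq:off} then yields the bounds of Li and Yau, apart from the value of the constants in the exponentials. The dimension enters only when $m_t$ and $d_t$ are evaluated.
\end{remark}

\begin{remark}
Under $CD(\rho,\infty)$ with any $\rho$, the same proof gives $p_{2t}(x,x)\le4/m_s(x)$ whenever $\tau(t)\ge4\tau(s)$. For $\rho<0$ one may take $s=t/8$ as long as $|\rho|t\le1/2$. The lower bound in \eqref{eq:diag} needs no assumption.
\end{remark}

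We can now describe the weights for which \eqref{eq:weight} holds. As in \cite{bbgm}, a Lyapunov function is a positive function $V$ in the $L^2(\mu)$-domain of $L$ such that $LV\le cV$ for a constant $c\ge 0$.

\begin{corollary}\label{cor:nash}
Assume $CD(0,\infty)$ and let $V_t=m_t^{-1/2}$.
\begin{enumerate}
\item[(i)] For all $t>0$ and $f\in L^2(\mu)$,
$$
\|P_{4t}f\|_2\le2\,\|fV_t\|_1,\qquad\|f\|_2^2\le8t\,\cE(f,f)+4\,\|fV_t\|_1^2 .
$$
Conversely, if a continuous function $V>0$ satisfies $\|P_tf\|_2\le\|fV\|_1$ for all $f$, then $V\ge V_t/2$.
\item[(ii)] Let $V$ be a continuous Lyapunov function and $\kappa>0$. The weighted Nash inequality
$$
\|f\|_2^{2+2/\kappa}\le C\big(\cE(f,f)+\|f\|_2^2\big)\,\|fV\|_1^{2/\kappa}
$$
holds for some $C$ if and only if $t^{-\kappa}V(x)^2m_t(x)$ is bounded away from $0$ for $x\in M$ and $0<t\le1$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Minkowski's inequality, $\|P_{4t}f\|_2\le\int|f(x)|\,p_{8t}(x,x)^{1/2}d\mu(x)$, and \eqref{eq:diag} gives the first bound in (i). The second one follows, because $\|f\|_2^2-\|P_{4t}f\|_2^2\le8t\,\cE(f,f)$ by the spectral theorem. For the converse, let $f\mu$ concentrate at a point $x$. This gives $p_{2t}(x,x)\le V(x)^2$, and we use \eqref{eq:diag} again.

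If the condition in (ii) holds, then $\|f\|_2^2\le8t\,\cE(f,f)+C't^{-\kappa}\|fV\|_1^2$ for $t\le1$. The choice $16t=\|f\|_2^2/(\cE(f,f)+\|f\|_2^2)$ gives the Nash inequality. Conversely, by \cite[Section 2]{bbgm}, this inequality and the Lyapunov condition imply $\|P_tf\|_2\le C''t^{-\kappa/2}\|fV\|_1$ for $t\le1$. We conclude by (i).
\end{proof}

\section{Mixing times and the spectrum}\label{sec:mixing}

In this section $CD(0,\infty)$ holds and $\mu$ is a probability measure. We let
$$
\delta_x(t)=\|\nu_t^x-\mu\|_{TV}=1-\int\min(p_t(x,\cdot),1)\,d\mu,\qquad\delta(t)=\sup_x\delta_x(t).
$$
The total variation and uniform mixing times are
$$
T_1(\eps)=\inf\{t:\delta(t)\le\eps\},\qquad T_\infty(\eps)=\inf\Big\{t:\sup_{x,y}|p_t(x,y)-1|\le\eps\Big\}.
$$

\begin{theorem}\label{thm:mixing}
For all $x\in M$, $t>0$, $q>1$ and $\theta>1$,
\begin{equation}\label{eq:mix}
R_q(\theta qt,x)\le\frac\theta{\theta-1}\log\frac1{1-\delta_x(t)} .
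\end{equation}
In particular $\|p_{4t}(x,\cdot)\|_2\le(1-\delta_x(t))^{-1}$, the bound \eqref{eq:unif} holds, and
$$
T_1(\eps/2)\le T_\infty(\eps)\le8\,T_1(\eps/4)\qquad\text{for }0<\eps\le1 .
$$
\end{theorem}

\begin{proof}
Let $\alpha=1/\theta$. Since $p^\alpha\ge\min(p,1)$ for $p\ge0$, we have $\int p_t(x,\cdot)^\alpha d\mu\ge1-\delta_x(t)$. So $R_\alpha(t,x)$ is at most the right-hand side of \eqref{eq:mix}, and Theorem \ref{thm:main} applies. The choice $q=\theta=2$ gives the $L^2$ bound. Then \eqref{eq:unif} follows from the Cauchy--Schwarz inequality in
$$
p_{8t}(x,y)-1=\int\big(p_{4t}(x,\cdot)-1\big)\big(p_{4t}(y,\cdot)-1\big)\,d\mu .
$$
Finally $(1-\eps/4)^{-2}-1\le\eps$ for $\eps\le1$, and $2\delta(t)\le\sup_{x,y}|p_t(x,y)-1|$.
\end{proof}

\begin{remark}
The asymptotically optimal factor between $L^1$ and $L^2$ is $2$. Suppose that $L$ has a spectral gap $\lambda_1>0$ and that $\delta_x(t)\le1-\eps$, and put $\ell=\log(1/\eps)$. Apply \eqref{eq:mix} with $q=2$, use the spectral gap after time $2\theta t$, and optimize over $\theta$. This gives $\|p_T(x,\cdot)-1\|_2\le\eps$ for
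$$
T=2t+2\sqrt{t\ell/\lambda_1}+\frac{3\ell}{2\lambda_1}.
$$
Now take $U(x)=\sqrt{1+x^2}+c$ on $\R$ and a starting point $x\to+\infty$. The diffusion reaches the origin, and mixes in total variation, in time $(1+o(1))x$. On the other hand $U'^2/4-U''/2\le1/4$, so the Feynman--Kac formula gives $p_{2t}(x,x)\ge(8\pi t)^{-1/2}e^{U(x)-t/2}$. Mixing in $L^2$ therefore takes a time at least $(2-o(1))x$.
\end{remark}

Assume from now on that $T_1(1/4)$ is finite, as it is when $M$ is compact. By \eqref{eq:unif}, $P_t$ is in the trace class for large $t$. So $-L$ has discrete spectrum $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, and we set
$$
\Lambda=\sup_{k\ge1}\frac{\log(k+1)}{\lambda_k}.
$$
We call $M$ homogeneous if the isometries which preserve $\mu$ act transitively. A sequence of spaces has a cutoff if $T_1(\eps)/T_1(1-\eps)\to1$ for all $\eps\in(0,1/2)$.

\begin{corollary}\label{cor:spectrum}
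\begin{enumerate}
\item[(i)] One always has $T_1(1/4)\ge\Lambda/24$. If $M$ is homogeneous, then also $T_1(1/4)\le3\Lambda/2$.
\item[(ii)] A sequence of such spaces has a cutoff if $\lambda_1\Lambda\to\infty$, and in particular if the multiplicity of $\lambda_1$ tends to infinity. For homogeneous spaces the condition $\lambda_1\Lambda\to\infty$ is also necessary.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) For $t>T_1(1/4)$, integrating \eqref{eq:unif} on the diagonal gives $\sum_{k\ge1}e^{-8t\lambda_k}\le7/9$. Hence
$$
8t\lambda_k\ge\log(9k/7)\ge\frac13\log(k+1)\qquad\text{for all }k\ge1 .
$$
If $M$ is homogeneous, $p_{2t}(x,x)$ does not depend on $x$. For $t=3\Lambda/2$ we then get
$$
4\,\delta(t)^2\le p_{2t}(x,x)-1=\sum_{k\ge1}e^{-2t\lambda_k}\le\sum_{k\ge1}(k+1)^{-3}<\frac14 .
$$

(ii) By (i) it is enough to know that a cutoff is equivalent to $\lambda_1T_1(1/4)\to\infty$. This is the criterion of Salez \cite{salez}. For completeness we derive it from \eqref{eq:mix}.

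Fix $\eps\le1/8$, $\eta\in(0,1)$ and $t>T_1(1-\eps)$. Let $h=p_{t'}(x,\cdot)$, where $t'=t(1+\eta)/(1-\eta)$. With $q=1+\eta$ and $\theta=1/(1-\eta)$, inequality \eqref{eq:mix} says that $\int h^{1+\eta}d\mu\le1/\eps$. Put $a=\eps^{-2/\eta}$. Then $\|h\I_{h>a}\|_1\le\eps$ and $\|h\I_{h\le a}\|_2\le\sqrt a$, so that
$$
\|P_sh-1\|_1\le2\eps+e^{-\lambda_1s}\sqrt a .
$$
It follows that
$$
T_1(2\eps)\le\frac{1+\eta}{1-\eta}\,T_1(1-\eps)+\Big(1+\frac1\eta\Big)\frac{\log(1/\eps)}{\lambda_1}.
$$
If $\lambda_1T_1(1/4)\to\infty$, the last term is $o(T_1(2\eps))$. Since $\eta$ and $\eps$ are arbitrarily small, there is a cutoff.

Conversely, an eigenfunction for $\lambda_1$ is bounded, by \eqref{eq:unif}. Testing against it gives $2\delta(t)\ge e^{-\lambda_1t}$. So $\lambda_1T_1(\eps)\ge\log(1/2\eps)$ for every $\eps$, and a cutoff forces $\lambda_1T_1(1/4)\to\infty$.
\end{proof}

\section{Gaussian semigroups on compact groups}\label{sec:groups}

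In infinite dimension the very existence of a density is at stake. Let $G$ be a compact connected metrizable group with Haar probability measure $\mu$. It is the projective limit of a sequence of compact connected Lie groups $G_j$. By a central Gaussian semigroup we mean a family $(\nu_t)_{t>0}$ of probability measures on $G$ whose image on each $G_j$ is the family of heat kernel measures, issued from the identity, of a bi-invariant Riemannian metric. Let
$$
t_*=\inf\{t>0:\ \nu_t\text{ is not singular with respect to }\mu\},\qquad t_Z=\inf\{t>0:\ Z(t)<\infty\},
$$
where $Z(t)$ is the trace of the convolution by $\nu_t$ on $L^2(G)$. These times may be $0$ or $\infty$.

For product semigroups on the infinite-dimensional torus, the existence and continuity of densities are classical \cite{berg}. On general groups they have been studied by A.~Bendikov and L.~Saloff-Coste \cite{bsc1,bsc2}, using the structure of $G$. The following statement needs no such information.

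\begin{theorem}\label{thm:groups}
The measure $\nu_t$ is singular for $t<t_*$ and absolutely continuous for $t>t_*$. For $q>1$ it has a density in $L^q(\mu)$ when $t>qt_*$, and it has a continuous density when $t>4t_*$. Moreover
$$
t_Z/4\le t_*\le t_Z/2 .
$$
In particular, if all the measures $\nu_t$ are absolutely continuous, then they all have continuous densities.
\end{theorem}

\begin{proof}
Let $p_t^j$ be the heat kernel of $G_j$, seen as a function on $G$. For fixed $t$ the sequence $(p_t^j)_j$ is a nonnegative martingale under $\mu$. It converges almost everywhere to the density $f_t$ of the absolutely continuous part of $\nu_t$.

Let $q>1$ and $t>qt_*$. Choose $s<t/q$ such that $\nu_s$ is not singular, and put $\alpha=qs/t<1$. By Jensen's inequality, $\int(p_s^j)^\alpha d\mu$ is nonincreasing in $j$. By Fatou's lemma it is therefore at least $\int f_s^\alpha d\mu$, which is positive. A bi-invariant metric has nonnegative Ricci curvature. So Theorem \ref{thm:main} applies on each $G_j$, and gives
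$$
\int(p_t^j)^q\,d\mu\le\Big(\int f_s^\alpha\,d\mu\Big)^{-(q-1)/(1-\alpha)} .
$$
The martingale is thus bounded in $L^q$, and $\nu_t=f_t\,\mu$ with $f_t\in L^q$. As $q$ may be close to $1$, the measure $\nu_t$ is absolutely continuous for all $t>t_*$. For $t>4t_*$ its density $f_{t/2}*f_{t/2}$ is a convolution of two functions of $L^2$, hence is continuous.

Finally $\|p_t^j\|_2^2$ is the trace of the semigroup at time $2t$ on $L^2(G_j)$, and it increases to $Z(2t)$. So $\nu_t$ has a density in $L^2$ if and only if $Z(2t)<\infty$. This gives $t_*\le t_Z/2\le2t_*$.
\end{proof}

\section{The log-concave measures on $\R^n$}\label{sec:convex}

We finally show how $m_t$ is evaluated, on a class which contains the main example of \cite{bbgm}. Let $U$ be a smooth convex function on $\R^n$ with $\int e^{-U}dx=1$, and let $\Phi_t$ be the flow of the equation $\dot x=-\nabla U(x)$. By convexity, $\Phi_t$ is $1$-Lipschitz and $|\nabla U|$ is nonincreasing along its trajectories. Put
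$$
B_t(x)=B\big(\Phi_t(x),3\sqrt{nt}\big).
$$

\begin{proposition}\label{prop:convex}
One has $m_t(x)\le\mu(B_t(x))\le e^{21n}\,m_{2t}(x)$, and therefore
\begin{equation}\label{eq:convex}
\frac1{4\,\mu(B_{t/2}(x))}\le p_t(x,x)\le\frac{4\,e^{21n}}{\mu(B_{t/16}(x))}.
\end{equation}
\end{proposition}

\begin{proof}
It\^o's formula and the monotonicity of $\nabla U$ give $\int|y-\Phi_t(x)|^2d\nu_t^x(y)\le2nt$. Hence $\nu_t^x(B_t(x))\ge7/9$, which proves the first inequality.

If $\nu_{2t}^x(A)\ge1/2$, then $1/2\le2/9+\sup_{B_t(x)}P_t\I_A$. So $P_t\I_A\ge1/4$ at some point of $B_t(x)$. By \eqref{eq:harnack}, $P_t\I_A\ge e^{-18n}/16$ on the whole of this ball. Integrating against $\mu$ gives $\mu(A)\ge e^{-21n}\mu(B_t(x))$. Now \eqref{eq:convex} follows from \eqref{eq:diag}.
\end{proof}

\begin{corollary}\label{cor:convex}
\begin{enumerate}
\item[(i)] The kernel $p_t$ is bounded for all $t>0$ if and only if the set $\Phi_t(\R^n)$ is bounded for all $t>0$.
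\item[(ii)] The operator $P_t$ is Hilbert--Schmidt for all $t>0$ if and only if
$$
\frac{U(x)}{|x|\sqrt{\log|x|}}\longrightarrow\infty\qquad\text{as }|x|\to\infty .
$$
\end{enumerate}
\end{corollary}

For $U(x)=(1+|x|^2)^{a/2}+c$ with $a\ge1$, these conditions reduce to $a>2$ and $a>1$, in agreement with \cite{kkr} and \cite{bbgm}.

\medskip

\begin{proof}
For fixed $r$, the function $z\mapsto\mu(B(z,r))$ is continuous, positive, and tends to $0$ at infinity. So (i) follows from \eqref{eq:convex}.

For (ii) we may assume that $U$ is minimal at $0$, so that $|\Phi_t(x)|\le|x|$. Let $g(R)=\inf_{|x|\ge R}|\nabla U(x)|$. By convexity,
$$
|\nabla U(x)|\ge\frac{U(x)-U(0)}{|x|}.
$$
Since $U$ grows at least linearly, $g(R_0)>0$ for some $R_0$, and every trajectory enters the ball $B(0,R_0)$. When the trajectory from $x$ reaches the sphere of radius $|x|/2$, the function $U$ has decreased by at least $g(|x|/2)\,|x|/2$. These two observations show that the condition in (ii) is equivalent to
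\begin{equation}\label{eq:g}
g(R)^2/\log R\longrightarrow\infty .
\end{equation}
The second one also gives
\begin{equation}\label{eq:drop}
U(x)-U(\Phi_t(x))\ge\min\big\{t\,g(|x|/2)^2,\ g(|x|/2)\,|x|/2\big\}.
\end{equation}

Assume \eqref{eq:g}. The ball $B(z,r)$ contains the set $(1-\eps)z+\eps B(0,1)$, where $\eps=\min(1,r)/(1+|z|)$. On this set $U\le U(z)+C$ by convexity, with $C$ independent of $z$. Hence $\mu(B(z,r))\ge c(r)(1+|z|)^{-n}e^{-U(z)}$, and \eqref{eq:convex} gives
$$
\tr P_{16t}\le C(t)\int(1+|x|)^n\,e^{U(\Phi_t(x))-U(x)}\,dx .
$$
This integral is finite for every $t>0$, by \eqref{eq:g} and \eqref{eq:drop}.

Assume now that \eqref{eq:g} fails. Then there are a constant $A$ and points $x_j\to\infty$ such that $|\nabla U(x_j)|\le a_j:=(A\log|x_j|)^{1/2}$. On the trajectory from $x_j$ choose points with norms $|x_j|,|x_j|-2,|x_j|-4,\dots$ down to $R_0$. For large $j$ we get at least $|x_j|/3$ points $z$, with disjoint unit balls and with $|\nabla U(z)|\le a_j$.

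Let $r=1+ta_j+3\sqrt{nt}$. If $|x-z|<1$, then $B_t(x)\subset B(z,r)$. For $|w|\le r$, convexity gives $U(z+w/r)\le U(z+w)+ra_j$, so that $\mu(B(z,1))\ge r^{-n}e^{-ra_j}\mu(B(z,r))$. By \eqref{eq:convex},
$$
\tr P_{2t}\ge\sum_z\frac{\mu(B(z,1))}{4\,\mu(B(z,r))}\ge\frac{|x_j|}{12}\,r^{-n}e^{-ra_j}=|x_j|^{1-tA-o(1)} .
$$
Letting $j$ tend to infinity, we see that $P_t$ is not Hilbert--Schmidt for $t<1/A$.
\end{proof}

\end{document}
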